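\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\def\E{\mathbf E}
\def\P{\mathbf P}
\def\eps{\epsilon}
\def\SS{\mathfrak X}
\def\Sym{\mathfrak S}
\def\MM{\mathcal M}
\def\Poi{\mathrm{Poi}}

\title{The law of random transpositions\\ on the giant component}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to $o(1)$ in total variation, the law of a composition of $t$ random transpositions of $n$ points on the giant component of its graph, whenever $(t-n/2)/n^{2/3}\to\infty$. It is the law of a random permutation with explicit cycle weights. Consequently, Schramm's $PD(1)$ limit holds precisely in this range, and the permutation of the giant component is asymptotically uniform, given its sign, precisely when $t/n\to\infty$. When the measure is weighted by $\theta^{\#\text{cycles}}$, we obtain the limit $PD(\theta)$ for every $\theta>0$, throughout the supercritical phase. The proofs rest on an identity between simple Hurwitz numbers and a marriage problem in a random bipartite graph.
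\end{abstract}

\section{Introduction}

Let $T_1,T_2,\dots$ be independent uniform transpositions of $\{1,\dots,n\}$, and let $\pi_t=T_t\circ\cdots\circ T_1$. Regard $T_1,\dots,T_t$ as the edges of a multigraph $G^t$, and let $V^t$ be the vertex set of its largest component, with ties decided by least elements. The set $V^t$ is invariant under $\pi_t$. How far is the restriction of $\pi_t$ to $V^t$ from a uniform permutation of this set?

Write $\SS(\sigma)$ for the list of cycle lengths of $\sigma$, in nonincreasing order, and put
$$c=2t/n=1+\eps .$$
Schramm~\cite{Sch} proved that if $\eps$ is positive and bounded away from zero, then $\SS(\pi_t)/|V^t|$ converges weakly to the Poisson-Dirichlet distribution $PD(1)$, just as for a uniform permutation. He asked what happens near $t=n/2$.

Weak convergence sees only the macroscopic cycles. Berestycki conjectured that in Schramm's range the whole restriction $\pi_t|_{V^t}$ is close to uniform in total variation (see \cite[Conjecture~1.3]{Te} and~\cite{JS}). Jain and Sawhney~\cite{JS} proved this for $t$ within about $\frac14n\log\log n$ of the mixing time $\frac12n\log n$ of~\cite{DS}.

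We will find the law of $\pi_t|_{V^t}$ as soon as there is a giant component. For $x>0$ and $j\ge1$, set
$$
c_-=\frac{x}{e^x-1},\qquad c_+=\frac{x}{1-e^{-x}},\qquad
w_j(x)=\int_{c_-j}^{c_+j}\frac{y^{j-1}e^{-y}}{(j-1)!}\,dy .
$$
For a permutation $\sigma$, denote by $\ell=\ell(\sigma)$ the number of its cycles and by $\mu_1\ge\dots\ge\mu_\ell$ their lengths. For $\theta>0$, let $Q^\theta_{m,k,x}$ be the probability measure on the permutations of sign $(-1)^k$ of an $m$-element set which is proportional to $\prod_{i}\theta\,w_{\mu_i}(x)$.

\begin{theorem}\label{t.main}
Suppose that $\eps^3n\to\infty$. Let $z>0$ solve $1-z=e^{-cz}$, and put $x=cz$. Let $m=|V^t|$, and let $k$ be the number of $j\le t$ for which $T_j$ acts inside $V^t$. Condition on $V^t$ and on the indices and values of the other transpositions. Then the total variation distance between the conditional law of $\pi_t|_{V^t}$ and $Q^1_{m,k,x}$ tends to zero in probability.
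\end{theorem}

No upper bound on $t$ is assumed. For this choice of $x$ we have $c_+=c$, while $c_-=c(1-z)$ is the dual parameter of the random graph. For example, $w_1=e^{-c(1-z)}-e^{-c}$. When $\eps$ is small, $w_j$ is close to the standard Gaussian measure of $[-\eps\sqrt j,\eps\sqrt j]$. Thus it is the cycles of length $O(\eps^{-2})$ that are suppressed.

The theorem gives three sharp thresholds. In parts (b) and (c) below, laws are conditioned as in the theorem, and limits of distances are in probability.

\begin{corollary}\label{c.main}
{\rm(a)} The law of $\SS(\pi_t)/|V^t|$ converges weakly to $PD(1)$ if and only if $\eps^3n\to\infty$.

{\rm(b)} Let $\eps^3n\to\infty$ and $L\to\infty$. Consider the list of cycle lengths exceeding $L$, for $\pi_t|_{V^t}$ and for a uniform permutation of $V^t$. The total variation distance between the two lists tends to zero if and only if $\eps^2L\to\infty$.

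{\rm(c)} Let $\eps^3n\to\infty$. The total variation distance between $\pi_t|_{V^t}$ and a uniform permutation of $V^t$ of the same sign tends to zero if and only if $t/n\to\infty$. If $c$ has a limit in $(1,\infty)$, this distance tends to
$$
d_{TV}\Bigl(\bigotimes_{j\ge1}\Poi(w_j/j),\ \bigotimes_{j\ge1}\Poi(1/j)\Bigr)>0,
$$
and the numbers of $j$-cycles in $V^t$ converge to independent $\Poi(w_j/j)$ variables. Here $w_j$ is evaluated at the limit of $x$.
\end{corollary}

In particular, Berestycki's conjecture, in the form stated in~\cite{JS}, is false for bounded $t/n$ and true for $t/n\to\infty$. (It concerns a slightly lazy walk, for which see the remark after the proof of the corollary.)

\medskip

Theorem~\ref{t.main} is really a statement about one component. Call a sequence of transpositions in $\Sym_m$ \emph{connected} if its multigraph is connected. Let $h_k(\sigma)$ be the number of connected sequences of length $k$ with composition $\sigma$. Up to normalization, these are the simple Hurwitz numbers. Let $P^\theta_{m,k}$ be the probability measure proportional to $\theta^{\ell(\sigma)}h_k(\sigma)$. When the \emph{surplus} $s=k-m+1$ is positive, define $x(m,k)>0$ as the solution of
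$$\tfrac x2\coth\tfrac x2=k/(m-1).$$

\begin{theorem}\label{t.conn}
Fix $\theta>0$. Let $m\ge2$, $k$ and $x$ vary in any way such that $s\to\infty$ and $x/x(m,k)\to1$. Then $d_{TV}(P^\theta_{m,k},Q^\theta_{m,k,x})\to0$.
\end{theorem}

The proof starts from an exact formula for
$$H_\sigma(\beta)=\sum_kh_k(\sigma)\beta^k/k!\,.$$
Let $\Gamma$ be a random bipartite graph with $m-1$ left vertices and with right vertices $[\ell]=\{1,\dots,\ell\}$. Each left vertex is joined to $i$ with probability $1-e^{-\beta\mu_i}$, and all edges are independent. For $A\subset[\ell]$, let $\mu(A)=\sum_{i\in A}\mu_i$, and let $\nu(A)$ be the number of left vertices with no neighbour outside $A$. Define the event
$$
\MM=\bigl\{\nu(\emptyset)=0,\text{ and }\nu(A)<\mu(A)\text{ for all }A\ne\emptyset\bigr\}.
$$
Think of $i$ as having $\mu_i$ seats. By Hall's theorem, $\MM$ says that the left vertices can all be seated, no matter which one of the $m$ seats is taken away. This is Postnikov's dragon marriage condition~\cite{Po}.

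\begin{theorem}\label{t.exact}
For $m\ge2$, $\sigma\in\Sym_m$ and $\beta>0$,
$$m!\,e^{-\beta\binom m2}H_\sigma(\beta)=\P[\MM].$$
\end{theorem}

For instance, when $\sigma$ is the identity of $\Sym_3$, both sides equal $(1-q)^4(1+4q+q^2)$, where $q=e^{-\beta}$.

\medskip

The parameter $\theta$ is included for the sake of T\'oth's model~\cite{To}. Let each transposition of $\{1,\dots,n\}$ occur at rate $c/n$ during the time interval $[0,1]$. Let $\pi$ be the composition, and reweight the measure by $\theta^{\ell(\pi)}$. For $\theta=2$ this represents the quantum Heisenberg ferromagnet on the complete graph. Set
$$
c_\theta=\theta\quad(\theta\le2),\qquad c_\theta=2\,\frac{\theta-1}{\theta-2}\log(\theta-1)\quad(\theta>2).
$$

\begin{theorem}\label{t.theta}
Fix $\theta>0$ and $c>c_\theta$, and let $z$ be the largest root in $[0,1)$ of $e^{-cz}=(1-z)/(1+(\theta-1)z)$. Under the weighted measure, the law of $\SS(\pi)/(zn)$ converges weakly to $PD(\theta)$. If $c<c_\theta$, the longest cycle has length $o(n)$ in probability.
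\end{theorem}

Poisson-Dirichlet limits for such weighted models were predicted by Goldschmidt, Ueltschi and Windridge~\cite{GUW}. On the complete graph, Bj\"ornberg proved the existence of large cycles for $\theta>1$ and large enough $c$~\cite{Bj1}, and found the critical point for integer $\theta$~\cite{Bj2}. For integer $\theta$, Bj\"ornberg, Fr\"ohlich and Ueltschi~\cite{BFU} showed that a family of expectations converges to the values predicted by $PD(\theta)$.

\medskip

We mention some further related work. Schramm's coupling was extended to other conjugacy classes in~\cite{BS}. Berestycki and Kozma~\cite{BK} used characters to compute the expected number of $j$-cycles exactly, in terms of an incomplete beta function. Theirs is the closest precursor of our method. The determinant in Section~\ref{s.mar} is a finite form of Okounkov's fermionic description of Hurwitz numbers~\cite{Ok}. Louf and Teyssier~\cite{LT} found the asymptotics of double Hurwitz numbers, for all cycle types, when the genus $\mathsf g$ satisfies $2\mathsf g/m-\log m\to\infty$. Lemma~\ref{l.fixk} below concerns simple Hurwitz numbers and typical cycle types, but allows the genus to tend to infinity at any speed.

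We do not obtain rates of convergence. Nor do we work out a scaling limit in the window $\eps^3n=O(1)$. There a component of surplus $s$ carries at most $s+1$ cycles, whose law is given by Theorem~\ref{t.exact} or by the ELSV formula~\cite{ELSV}.

\subsection*{Notations}

Constants $C$, and those implied by $O(\cdot)$ and $\asymp$, are universal or depend only on $\theta$, except where further parameters have been fixed.

\begin{center}
\begin{tabular}{ll}
$m,\ k,\ s$ & numbers of points and of transpositions; $s=k-m+1$\\
$\ell,\ \mu_i$ & number and lengths of the cycles of $\sigma$\\
$h_k,\ H_\sigma$ & counts of connected sequences; their generating function\\
$\Gamma,\ \nu,\ \MM$ & the bipartite graph, its counts, the marriage event\\
$w_j$ & the cycle weights\\
$\varsigma(x),\ g(x)$ & $2\sinh(x/2)$ and $\log(\varsigma(x)/x)$\\
$\kappa=\kappa(x)$ & $2\log\cosh(x/4)$\\
$R_\sigma(x)$ & $\P[\MM\mid\nu(\emptyset)=0]$ when $\beta=x/m$\\
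$\psi(y),\ D(\sigma)$ & $y^{-1/4}e^{-y/2}$ and $\sum_i\psi(\kappa\mu_i)$\\
$p(\lambda,j)$ & $e^{-\lambda}\lambda^j/j!$
\end{tabular}
\end{center}

\section{Marriages}\label{s.mar}

In this section we prove Theorem~\ref{t.exact} and extract a positivity property from it. We first use characters to write $H_\sigma$ as an alternating sum over chains of subsets of $[\ell]$. An involution then turns this sum into the probability of $\MM$. Similar alternating sums occur in Reineke's solution of the Harder-Narasimhan recursion~\cite{Re}.

\begin{lemma}\label{l.chain}
We have
$$
m!\,e^{-\beta\binom m2}H_\sigma(\beta)=\sum(-1)^{r-1}\,
\P\bigl[\nu(\emptyset)=0,\ \nu(A_p)\ge\mu(A_p)\text{ for }0<p<r\bigr],
$$
where the sum is over all chains $\emptyset=A_0\subsetneq A_1\subsetneq\dots\subsetneq A_r=[\ell]$.
\end{lemma}

\begin{proof}
For $B\subset[\ell]$, let $\sigma_B$ be the restriction of $\sigma$ to the cycles indexed by $B$. Let $F_B$ be defined like $H_{\sigma_B}(\beta)$, but without the requirement of connectedness; $F_\emptyset=1$. We work with commuting variables $u_1,\dots,u_\ell$ satisfying $u_i^2=0$, and write $u_B=\prod_{i\in B}u_i$. Each component of a sequence is a union of cycles of its composition. Hence
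\begin{equation}\label{e.tau}
\tau(\omega):=\sum_Bu_B\,\omega^{\mu(B)}F_B=\exp\Bigl(\sum_{B\ne\emptyset}u_B\,\omega^{\mu(B)}H_{\sigma_B}(\beta)\Bigr).
\end{equation}
The sum of all transpositions acts in the irreducible representation $\lambda$ as the sum $\mathrm{ct}(\lambda)$ of the contents of $\lambda$. Therefore
$$F_B=\sum_{\lambda\vdash\mu(B)}\frac{\dim\lambda}{|\lambda|!}\,\chi_\lambda(\sigma_B)\,e^{\beta\,\mathrm{ct}(\lambda)}.$$

Let $\varphi(\zeta)=\prod_i(1+u_i\zeta^{\mu_i})=\sum_a\varphi_a\zeta^a$. For $\lambda$ with at most $m$ rows, put $y_p=\lambda_p-p$, $1\le p\le m$. With $m\times m$ determinants, and with $1/a!=0$ for $a<0$, we have
$$
\omega^{|\lambda|}\frac{\dim\lambda}{|\lambda|!}=\det\Bigl[\frac{\omega^{y_p+i}}{(y_p+i)!}\Bigr]_{i,p},\qquad
\sum_{\mu(B)=|\lambda|}u_B\,\chi_\lambda(\sigma_B)=\det[\varphi_{y_p+j}]_{p,j},
$$
and $\mathrm{ct}(\lambda)=\frac12\sum_p\bigl(y_p(y_p+1)-p(p-1)\bigr)$. The first and third identities are standard~\cite{Mac}. The second is the Frobenius character formula, because
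$$\prod_i\Bigl(1+u_i\sum_p\zeta_p^{\mu_i}\Bigr)=\prod_p\varphi(\zeta_p).$$
The Cauchy-Binet formula now gives $\tau=\det[K_{ij}]_{1\le i,j\le m}$, where, writing $a=\mu(B)$,
$$
K_{ij}=\sum_Bu_B\,\frac{\omega^{a+i-j}}{(a+i-j)!}\,e^{\beta(a(a+1)/2-aj)}.
$$
Define $K_{0j}$ by the same formula. The $m\times m$ matrix $K$ is invertible, since it is unitriangular modulo the $u_i$. Also $\partial_\omega K_{ij}=K_{i-1,j}$, and so
\begin{equation}\label{e.der}
\partial_\omega\log\tau=\sum_{i,j=1}^mK_{i-1,j}(K^{-1})_{ji}=\sum_{j=1}^mK_{0j}(K^{-1})_{j1}.
\end{equation}

Set $\omega=1$. The part of $K$ coming from $B=\emptyset$ has inverse $E$, with $E_{lj}=(-1)^{l-j}/(l-j)!$. Let $J=KE$, including the row $i=0$. The right side of~\eqref{e.der} is unchanged if $K$ is replaced by $J$. We have $J_{ij}=\delta_{ij}+\sum_{B\ne\emptyset}u_BJ^B_{ij}$, where $J^B_{ij}=0$ for $j>a+i$. When $a+i\le m$, the binomial theorem gives
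\begin{equation}\label{e.J}
J^B_{ij}=e^{\beta(a(a+1)/2-aj)}\,\frac{(1-e^{-\beta a})^{a+i-j}}{(a+i-j)!}.
\end{equation}
Expand $J^{-1}$ as a geometric series, and take the coefficient of $u_{[\ell]}$ in~\eqref{e.der}. By~\eqref{e.tau},
$$
m\,H_\sigma(\beta)=\sum_{(B_1,\dots,B_r)}(-1)^{r-1}\sum_{i_1,\dots,i_{r-1}=1}^m\ \prod_{p=1}^rJ^{B_p}_{i_p,i_{p-1}},\qquad i_0=1,\quad i_r=0.
$$
The outer sum is over ordered partitions of $[\ell]$ into nonempty sets.

Put $A_p=B_1\cup\dots\cup B_p$, $a_p=\mu(B_p)$ and $d_p=a_p+i_p-i_{p-1}$. In a nonzero term every $d_p$ is nonnegative. This implies $a_p+i_p\le a_p+\dots+a_r\le m$, so that~\eqref{e.J} applies and the restrictions $i_p\le m$ are automatic. Since $i_p=1+d_1+\dots+d_p-\mu(A_p)$, the inner sum ranges over $d_p\ge0$ such that
$$d_1+\dots+d_r=m-1,\qquad d_1+\dots+d_p\ge\mu(A_p)\quad(p<r).$$
The same expression for $i_p$ gives
$$\sum_p\Bigl(\frac{a_p(a_p+1)}2-a_pi_{p-1}\Bigr)=\binom m2-\sum_pd_p\bigl(m-\mu(A_p)\bigr).$$
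Thus, after multiplication by $(m-1)!\,e^{-\beta\binom m2}$, the summand is
$$
(m-1)!\prod_p\frac1{d_p!}\Bigl(e^{-\beta(m-\mu(A_p))}(1-e^{-\beta a_p})\Bigr)^{d_p}.
$$
This is the probability that, for each $p$, exactly $d_p$ left vertices have a neighbour in $B_p$ and none outside $A_p$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.exact}]
Fix $\Gamma$ with $\nu(\emptyset)=0$. The function $f=\nu-\mu$ is supermodular, with $f(\emptyset)=0$ and $f([\ell])=-1$. Let $\mathcal B$ be the family of nonempty $A$ with $f(A)\ge0$. By Lemma~\ref{l.chain}, it suffices to show that when $\mathcal B\ne\emptyset$, there are as many chains in $\mathcal B$ of even size as of odd size. The empty chain is included in this count.

Choose $A^*\in\mathcal B$ maximizing $f$. It maximizes $f$ among all sets. For $A\in\mathcal B\cup\{\emptyset\}$ we therefore have
$$f(A\cup A^*)\ge f(A)+f(A^*)-f(A\cap A^*)\ge0,$$
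so $A\cup A^*\in\mathcal B$. Given a chain, let $A$ be its largest member not containing $A^*$, or $\emptyset$ if there is none. Remove $A\cup A^*$ from the chain if it is present, and insert it otherwise. The result is a chain with the same $A$. This is an involution that changes the parity of the size.
\end{proof}

The next lemma will allow us to pass from $H_\sigma$ to its coefficients. Its proof is the usual decomposition of the faces of a simple polytope by means of a generic linear functional. The polytope in question is a transportation polytope. For $\sigma$ the identity, its faces were counted by Pak~\cite{Pak}.

\begin{lemma}\label{l.pos}
There is a finite, nonnegative, symmetric measure $\mathfrak m_\sigma$ on $\mathbb R$, of compact support, such that
$$H_\sigma(\beta)=\beta^{m+\ell-2}\int e^{\beta y}\,d\mathfrak m_\sigma(y).$$
\end{lemma}

\begin{proof}
Consider nonnegative flows on $\Gamma$ in which every left vertex sends $1$ and the right vertex $i$ receives $\mu_i-1/\ell$. By the supply-demand form of Hall's theorem, such a flow exists if and only if $\nu(A)\le\mu(A)-|A|/\ell$ for all $A$. This is exactly $\MM$. The support of a flow is connected and spanning, because $\mu(A)-|A|/\ell$ is an integer only for $A=\emptyset$ and $A=[\ell]$.

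Give the edges of the complete bipartite graph costs that are linearly independent over $\mathbb Q$. The support of a cheapest flow contains no cycle. Hence on $\MM$ the cheapest flow is unique, and its support is a spanning tree.

Suppose that a spanning tree $\mathcal T$ supports a flow. Call an edge $e\notin\mathcal T$ \emph{improving} if sending flow along $e$ and back through $\mathcal T$ lowers the cost. Any other flow differs from the one on $\mathcal T$ by a nonnegative combination of such circuits. Moreover, the flow on $\mathcal T$ is positive on each of its edges. So $\mathcal T$ is optimal for $\Gamma$ if and only if $\Gamma$ contains $\mathcal T$ and no improving edge. Writing $\mu_e=\mu_i$ for an edge $e$ at $i$, we get
$$
\P[\MM]=\sum_{\mathcal T}\ \prod_{e\in\mathcal T}\Bigl(\beta\int_0^{\mu_e}e^{-\beta y}\,dy\Bigr)\prod_{e\text{ improving}}e^{-\beta\mu_e}.
$$
Each tree has $m+\ell-2$ edges, so Theorem~\ref{t.exact} gives the representation. Finally, $h_k(\sigma)=0$ unless $k\equiv m-\ell\pmod2$. The Laplace transform of $\mathfrak m_\sigma$ is therefore even, and $\mathfrak m_\sigma$ is symmetric.
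\end{proof}

\section{Small pieces}\label{s.small}

The goal of this section is to show that $h_k(\sigma)$ is nearly proportional to $\prod_iw_{\mu_i}$ for typical $\sigma$, and to bound it for all $\sigma$.

Take $\beta=x/m$, and condition on $\nu(\emptyset)=0$. The neighbourhoods $\Gamma_1,\dots,\Gamma_{m-1}$ of the left vertices are then independent nonempty sets, with
$$\P[\Gamma_a\subset A]=(e^{\beta\mu(A)}-1)/(e^x-1).$$
Let $R_\sigma(x)$ be the conditional probability of $\MM$. With $\varsigma(x)=2\sinh(x/2)$, Theorem~\ref{t.exact} reads
\begin{equation}\label{e.R}
m!\,H_\sigma(x/m)=\varsigma(x)^{m-1}R_\sigma(x).
\end{equation}
Note that $R_\sigma\le1$, with equality when $\sigma$ is an $m$-cycle.

Put $g(x)=\log(\varsigma(x)/x)$ and $\kappa=\kappa(x)=2\log\cosh(x/4)$. The function $g$ is increasing and convex, with
$$xg'(x)=\tfrac x2\coth\tfrac x2-1\le x^2/12,\qquad x^2g''(x)=1-x^2/\varsigma(x)^2.$$
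Both $\kappa$ and $xg'(x)$ are of order $\min\{x^2,x\}$. The number $x(m,k)$ solves $(m-1)xg'(x)=s$, and so $\kappa m\asymp s$ whenever $x\sim x(m,k)$.

Since $c_+=c_-+x$, we may write
\begin{equation}\label{e.wpoi}
w_j=\P[X<j\le X+Y],
\end{equation}
where $X$ and $Y$ are independent Poisson variables with means $c_-j$ and $xj$. We will use the bounds
\begin{equation}\label{e.w}
1-w_j\le2e^{-\kappa j},\qquad w_j\le C\sqrt{\kappa j}.
\end{equation}
For the first, the exponential Markov inequality with parameter $\pm x/2$ bounds each of $\P[X\ge j]$ and $\P[X+Y<j]$ by $\exp(-j\frac x2\tanh\frac x4)\le e^{-\kappa j}$. For the second, the integral defining $w_j$ is over an interval of length $xj$, and the integrand is $O(j^{-1/2})$. That interval contains $[j,j+xj/2]$ and is contained in $[0,j+xj]$. By the central limit theorem for the Gamma distribution, it follows that
\begin{equation}\label{e.w2}
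\inf_{\kappa j\ge\eta}w_j>0,\qquad\sup_{\kappa j\le K}w_j<1\qquad(0<\eta,K<\infty),
\end{equation}
where both $x$ and $j$ vary.

\begin{lemma}\label{l.tail}
For every $A\subset[\ell]$,
$$\P[\nu(A)\ge\mu(A)]\le\exp\bigl(-\kappa\min\{\mu(A),m-\mu(A)\}\bigr).$$
\end{lemma}

\begin{proof}
Let $\alpha=\mu(A)/m$. The variable $\nu(A)$ is binomial, so the probability is at most
$$
e^{-x\alpha m/2}\,\E e^{x\nu(A)/2}\le e^{-x\alpha m/2}\Bigl(\frac{e^{x/2}+e^{\alpha x}}{e^{x/2}+1}\Bigr)^m=\Bigl(\frac{\cosh((1-2\alpha)x/4)}{\cosh(x/4)}\Bigr)^m.
$$
By convexity, $\log\cosh((1-2\alpha)x/4)\le|1-2\alpha|\log\cosh(x/4)$.
\end{proof}

Let $\psi(y)=y^{-1/4}e^{-y/2}$ and $D(\sigma)=\sum_i\psi(\kappa\mu_i)$. A bound on $D(\sigma)$ says that few cycles have length of order $1/\kappa$ and that none is much shorter. In that case the constraints in $\MM$ that matter are those for a single short cycle and for its complement. Different short cycles involve almost disjoint sets of left vertices, and each contributes a factor~\eqref{e.wpoi}.

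\begin{lemma}\label{l.prod}
Let $m,x,x',\sigma$ vary so that $\kappa m\to\infty$, $x'/x\to1$ and $D(\sigma)=O(1)$, where $\kappa=\kappa(x)$. Then $R_\sigma(x')\sim\prod_iw_{\mu_i}(x)$.
\end{lemma}

\begin{proof}
Fix $K$, and let $I=\{i:\kappa\mu_i\le K\}$. The bound on $D$ implies that the numbers $\kappa\mu_i$ are bounded away from zero, that $|I|$ is bounded, and that
$$\sum_ie^{-3\kappa\mu_i/4}=O(1),\qquad\sum_{i\notin I}e^{-3\kappa\mu_i/4}\le\delta(K),$$
where $\delta(K)\to0$ as $K\to\infty$. By~\eqref{e.w} and~\eqref{e.w2}, the product $\prod_iw_{\mu_i}$ is bounded away from zero, and $\prod_{i\notin I}w_{\mu_i}=1-O(\delta(K))$.

Sample $\Gamma$ with parameter $x'$. Eventually $\kappa(x')\ge3\kappa/4$. Consider the sets $A$ such that neither $A$ nor its complement is contained in $I$. By Lemma~\ref{l.tail}, the probability that one of them violates its constraint is at most
$$2\sum_{A\not\subset I}e^{-3\kappa\mu(A)/4}\le2\,\delta(K)\prod_i(1+e^{-3\kappa\mu_i/4})=O(\delta(K)).$$
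Let $\MM_I$ be the event that the constraints hold for all nonempty subsets of $I$ and for their complements. It now suffices to prove, for fixed $K$, that $\P[\MM_I]=\prod_{i\in I}w_{\mu_i}+o(1)$.

We may assume that $I\ne\emptyset$. Then $x$ is bounded and $x\asymp\sqrt\kappa$. Also $\mu_i\asymp1/\kappa$ for $i\in I$, and $\mu(I)=o(m)$. For $i\in I$, define
\begin{gather*}
X_i=\#\{a:\Gamma_a=\{i\}\},\qquad Y_i=\#\{a:\Gamma_a\cap I=\{i\}\ne\Gamma_a\},\\
Y^*=\#\{a:|\Gamma_a\cap I|\ge2\}.
\end{gather*}
The constraint for the complement of $A$ says that at least $\mu(A)$ left vertices have a neighbour in $A$. Hence
\begin{equation}\label{e.sand}
\bigcap_{i\in I}\{X_i+Y^*<\mu_i\le X_i+Y_i\}\subset\MM_I\subset\bigcap_{i\in I}\{X_i<\mu_i\le X_i+Y_i+Y^*\}.
\end{equation}
A left vertex has a neighbour in $I$ with probability $O(\mu(I)/m)=o(1)$. The total variation distance between a binomial variable and the Poisson variable of the same mean is at most the success probability. So, at a cost of $o(1)$, we may take all the $X_i$, $Y_i$ and $Y^*$ to be independent Poisson variables with their original means. With $c_-=c_-(x)$, these means are
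\begin{align*}
\E X_i&=(m-1)\frac{e^{x'\mu_i/m}-1}{e^{x'}-1}=c_-\mu_i+O\Bigl(|x'-x|\mu_i+\frac{x\mu_i^2+\mu_i}m\Bigr),\\
\E Y_i&=(1+o(1))\,x\mu_i,\qquad \E Y^*=O\bigl(x\,\mu(I)^2/m\bigr).
\end{align*}
Since $\kappa m\to\infty$, they differ from $c_-\mu_i$, $x\mu_i$ and $0$ by $o(\sqrt{\mu_i})$, for every $i\in I$.

As $c_-$ is bounded away from zero, replacing $X_i$ by $X_i^0\sim\Poi(c_-\mu_i)$ costs $o(1)$ in total variation. Independently of the $X_i^0$, couple $Y_i$ with $Y_i^0\sim\Poi(x\mu_i)$ so that $\E|Y_i-Y_i^0|=o(\sqrt{\mu_i})$. The atoms of $X_i^0$ have mass $O(\mu_i^{-1/2})$. Therefore both outer events in~\eqref{e.sand} have probability
$$\prod_{i\in I}\P[X_i^0<\mu_i\le X_i^0+Y_i^0]+o(1).$$
By~\eqref{e.wpoi}, this completes the proof.
\end{proof}

When $x$ is small, most permutations have many cycles much shorter than $1/\kappa$. The following bound will show that they do not contribute.

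\begin{lemma}\label{l.upper}
Let $x\le1$ and $I\subset\{2,\dots,\ell\}$, with $|I|\le xm$. Then
$$R_\sigma(x)\le\prod_{i\in I}Cx\sqrt{\mu_i}\,.$$
\end{lemma}

\begin{proof}
Assume that $r=|I|\ge1$. Let $X_i$ be as above, and now let $Y_i$ count the $a$ with $i\in\Gamma_a$ and $|\Gamma_a|\ge2$. On $\MM$ we have $\mu_i-Y_i\le X_i<\mu_i$.

Reveal all the neighbourhoods of size at least $2$. The remaining $N$ left vertices choose singletons independently, with probabilities $q_i$ proportional to $e^{\beta\mu_i}-1$. Since $1\notin I$, we have $q:=\sum_{i\in I}q_i\le r/(r+1)$. The Poisson probabilities satisfy $p(\lambda,j)\le C(1+\max\{\lambda,j\})^{-1/2}$ and $p(N,N)\asymp(1+N)^{-1/2}$. Hence the conditional probability that $X_i=j_i$ for all $i\in I$ is
$$
\frac{p\bigl(N(1-q),N-\sum j_i\bigr)}{p(N,N)}\prod_{i\in I}p(Nq_i,j_i)\le C\sqrt{r+1}\,\prod_{i\in I}\frac C{\sqrt{1+j_i}}.
$$
The sum of $(1+j)^{-1/2}$ over nonnegative $j\in[\mu_i-Y_i,\mu_i)$ is at most $2Y_i/\sqrt{\mu_i}$. Thus $R_\sigma(x)\le C^r\,\E\prod_{i\in I}(Y_i/\sqrt{\mu_i})$.

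A given left vertex is counted by $Y_i$ with probability at most $\beta\mu_i$. For $B\subset I$ with $|B|\ge2$, it is counted by every $Y_i$, $i\in B$, with probability at most $(2/x)\prod_{i\in B}\beta\mu_i$. Expand $\prod Y_i$ by choosing a left vertex for each $i\in I$ in turn. There are at most $m$ new vertices to choose from, and at most $r$ old ones, each of which costs an extra factor of at most $2/x$. So
$$\E\prod_{i\in I}Y_i\le(m+2r/x)^r\prod_{i\in I}\beta\mu_i\le\prod_{i\in I}3x\mu_i.\qedhere$$
\end{proof}

We now fix the number of transpositions. With $x_0=x(m,k)$, put
$$
M=\frac{2\,k!\,(m/x_0)^k\,\varsigma(x_0)^{m-1}}{m!\,\sqrt{2\pi\bigl(k-(m-1)x_0^2/\varsigma(x_0)^2\bigr)}}\,.
$$

\begin{lemma}\label{l.fixk}
Let $s\to\infty$ and $x\sim x_0$, and let $\sigma$ have sign $(-1)^k$. If $\ell>s+1$, then $h_k(\sigma)=0$. Otherwise
\begin{equation}\label{e.hup}
h_k(\sigma)\le C\,M\,R_\sigma(x_0)\sqrt{s/(s+2-\ell)}\,.
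\end{equation}
If $D(\sigma)=O(1)$ and $\ell=o(\sqrt s)$, then
\begin{equation}\label{e.hasy}
h_k(\sigma)\sim M\prod_iw_{\mu_i}(x).
\end{equation}
\end{lemma}

\begin{proof}
Let $\beta=x_0/m$, and let $d=s+1-\ell$, which is even. Lemma~\ref{l.pos} shows that $h_k(\sigma)=0$ for $d<0$, and that otherwise $h_k(\sigma)/k!=\int y^d\,d\mathfrak m_\sigma(y)/d!$. Let $Y$ have law proportional to $e^{\beta y}d\mathfrak m_\sigma(y)$. By the symmetry of $\mathfrak m_\sigma$, for $d>0$,
\begin{equation}\label{e.coef}
h_k(\sigma)\,\beta^k/k!=2H_\sigma(\beta)\,\E\bigl[p(\beta Y,d)\,1_{Y>0}\bigr].
\end{equation}
For $d=0$, the left side is in any case at most $H_\sigma(\beta)$.

Put $\gamma=x_0g''(x_0)/g'(x_0)$, which is positive and bounded. Then
$$k-(m-1)x_0^2/\varsigma(x_0)^2=s(1+\gamma).$$
So~\eqref{e.hup} follows from~\eqref{e.R} and the bound $p(\lambda,d)\le C/\sqrt{1+d}$.

For~\eqref{e.hasy}, we may assume that $\gamma$ converges. Let $\xi=(\beta Y-s)/\sqrt s$. Fix $u\in\mathbb R$, and put $x'=x_0(1+u/\sqrt s)$. By Lemma~\ref{l.pos} and~\eqref{e.R},
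$$
\E e^{u\xi}=e^{-u\sqrt s}\,\Bigl(1+\frac u{\sqrt s}\Bigr)^{1-\ell}e^{(m-1)(g(x')-g(x_0))}\,\frac{R_\sigma(x')}{R_\sigma(x_0)}.
$$
The second factor tends to $1$, and so does the last, by Lemma~\ref{l.prod}. Since $g''\sim g''(x_0)$ between $x_0$ and $x'$, Taylor's formula gives
$$(m-1)\bigl(g(x')-g(x_0)\bigr)=u\sqrt s+\gamma u^2/2+o(1).$$
Hence $\xi$ converges in law to a centered Gaussian, possibly degenerate, with variance $\lim\gamma$.

We have $d=s+o(\sqrt s)$. By Stirling's formula, the functions $\xi\mapsto\sqrt{2\pi s}\,p(s+\xi\sqrt s,d)$ on $\xi>-\sqrt s$ are uniformly bounded and converge locally uniformly to $e^{-\xi^2/2}$. The expectation in~\eqref{e.coef} is therefore asymptotic to $(2\pi s(1+\gamma))^{-1/2}$. Thus $h_k(\sigma)\sim MR_\sigma(x_0)$, and Lemma~\ref{l.prod} finishes the proof.
\end{proof}

\section{Cycle weights}\label{s.weights}

Here we collect what is needed about $Q^\theta_{m,k,x}$, using the conditioning method of Arratia, Barbour and Tavar\'e~\cite{ABT2}. Fix $\theta>0$. For nonnegative weights $v=(v_j)$, put
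$$Z_m(v)=\frac1{m!}\sum_{\sigma\in\Sym_m}\prod_i\theta v_{\mu_i},$$
and let $Z_m^\pm(v)$ be the part of this sum with a prescribed sign. The $Z_m(v)$ are the coefficients of $\exp(\theta\sum_jv_j\zeta^j/j)$. Consequently $mZ_m=\theta\sum_jv_jZ_{m-j}$, and
\begin{equation}\label{e.Zup}
Z_m(v)\le\frac{\theta\max_{j\le m}v_j}m\,\exp\Bigl(\theta\sum_{j\le m}\frac{v_j}j\Bigr).
\end{equation}

Let $N_j$ be independent Poisson variables with means $\theta w_j/j$, and let $U_L=\sum_{j\le L}jN_j$. The symbol $\pm$ in an event involving $U_L$ will prescribe the parity of $\sum_{j\le L}N_j$. Under $Q^\theta_{m,k,x}$, the cycle counts are distributed as $(N_j)_{j\le m}$ conditioned on $\{U_m=m,\pm\}$. If the $w_j$ are replaced by $1$ and the parity is left free, we get the Ewens measure, which is proportional to $\theta^{\ell(\sigma)}$.

Let $U$ be the sum of the points of a Poisson process of intensity $\theta\,dy/y$ on $(0,1]$. It has no atoms, and its support is $[0,\infty)$. So
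$$f_\theta(y)=\frac\theta y\,\P[y-1<U<y]$$
is positive and continuous for $y>0$.

\begin{lemma}\label{l.llt}
If $L\to\infty$, $\kappa L\to\infty$ and $i/L\to y\in(0,\infty)$, then for either parity
$$L\,\P[U_L=i,\pm]\to f_\theta(y)/2.$$
The same holds with all $w_j$ replaced by $1$.
\end{lemma}

\begin{proof}
By~\eqref{e.w}, for each $\delta>0$ we have $w_j\to1$ uniformly in $j\ge\delta L$, and $\sum_{j\le\delta L}w_j/j\to\infty$. The first fact, together with $w_j\le1$, shows that $U_L/L\to U$ in law. The second gives, for real $u$,
$$
\Bigl|\E\,(-1)^{\sum_{j\le L}N_j}e^{\sqrt{-1}\,uU_L/L}\Bigr|=\exp\Bigl(-\theta\sum_{j\le L}\frac{w_j}j\bigl(1+\cos(uj/L)\bigr)\Bigr)\to0.
$$
Thus the parity is asymptotically fair and independent of $U_L/L$. Size biasing the Poisson variables yields
$$i\,\P[U_L=i,\pm]=\theta\sum_{j\le L}w_j\,\P[U_L=i-j,\mp].$$
Since $U$ has no atoms, the right side tends to $\frac\theta2\P[y-1<U<y]$.
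\end{proof}

In particular, if $m\to\infty$ and $\kappa m\to\infty$, then
\begin{equation}\label{e.Zlow}
Z^\pm_m(w)=e^\Lambda\,\P[U_m=m,\pm]\asymp e^\Lambda/m,\qquad\Lambda:=\theta\sum_{j\le m}w_j/j.
\end{equation}

\begin{lemma}\label{l.Q}
Suppose that $m\to\infty$ and $\kappa m\to\infty$, and let $Q=Q^\theta_{m,k,x}$.

{\rm(a)} If $L\to\infty$ and $\kappa L\to\infty$, then the lists of cycle lengths exceeding $L$ under $Q$ and under the Ewens measure are at total variation distance $o(1)$. Moreover, $\SS(\sigma)/m$ converges weakly to $PD(\theta)$ under $Q$.

{\rm(b)} Let $J_1,\dots,J_r$ be disjoint sets of lengths, all $o(m)$, such that each sum $\theta\sum_{j\in J_a}w_j/j$ has a finite limit. Under $Q$, the numbers of cycles with lengths in $J_1,\dots,J_r$ converge to independent Poisson variables with these limits as means. The same holds with all $w_j$ replaced by $1$.
\end{lemma}

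\begin{proof}
(a) Decreasing $L$ if necessary, assume that $L=o(m)$. Use primes for probabilities with $w_j\equiv1$. For a list $\mathcal L$ of lengths exceeding $L$ with sum $m-i$, the ratio of its probability under $Q$ to its Ewens probability is
$$
\exp\Bigl(\theta\sum_{L<j\le m}\frac{1-w_j}j\Bigr)\cdot\prod_{j\in\mathcal L}w_j\cdot
\frac{\P[U_L=i,\pm]}{\P'[U_L=i]}\cdot\frac{\P'[U_m=m]}{\P[U_m=m,\pm]}.
$$
It suffices to show that this tends to $1$ in Ewens probability.

The first factor tends to $1$ by~\eqref{e.w}. So does the second, since the expected number of $j$-cycles is $O(1/j)$ for $j\le m/2$, and at most one cycle is longer than $m/2$. By~\cite{ABT1}, when $L=o(m)$ the Ewens counts of cycles of lengths $1,\dots,L$ are within $o(1)$ in total variation of independent $\Poi(\theta/j)$ variables. Hence $i/L\to U$ in law. By Lemma~\ref{l.llt}, the last two factors tend to $1/2$ and to $2$.

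Under the Ewens measure $\SS(\sigma)/m$ converges to $PD(\theta)$~\cite{ABT2}. Choosing $L=o(m)$ gives the second assertion.

(b) A joint factorial moment is a sum, over tuples of lengths $(j_1,\dots,j_b)$ in the given sets, of
$$\frac{\P[U_m=m-j_1-\dots-j_b,\pm]}{\P[U_m=m,\pm]}\,\prod_a\frac{\theta w_{j_a}}{j_a},$$
with the appropriate parities. The ratio tends to $1$ uniformly, by Lemma~\ref{l.llt}.
\end{proof}

\section{Conclusion}

\begin{proof}[Proof of Theorem~\ref{t.conn}]
We may assume that $m$ is constant or tends to infinity. If it is constant, then $k,x\to\infty$ and $w_j\to1$. A uniform sequence of $k$ transpositions is then connected with probability tending to $1$, and its composition is asymptotically uniform given its sign. This settles the first case, so let $m\to\infty$.

Recall that $\kappa m\asymp s$. With a large constant $C_0$, put
$$v_j=C_0\sqrt{\kappa j}\quad\text{if }j<m/(s+1),\qquad v_j=1\quad\text{otherwise}.$$
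Then $w_j\le v_j$ by~\eqref{e.w}. We claim that $R_\sigma(x_0)\le\prod_iv_{\mu_i}$ whenever $\ell\le s+1$. If $x_0>1$, this is trivial, as all $v_j\ge1$. If $x_0\le1$, apply Lemma~\ref{l.upper} to $I=\{i:\mu_i<m/(s+1)\}$. This is allowed because $\mu_1\ge m/\ell\ge m/(s+1)$ and $|I|\le s\le x_0m$.

Let $\tilde v_j=v_j(1+\psi(\kappa j))$. These weights are uniformly bounded. Summing separately over $j<m/(s+1)$ and $j\ge m/(s+1)$, and using~\eqref{e.w}, we find that
$$\theta\sum_{j\le m}\tilde v_j/j\le\Lambda+O(1),\qquad\Lambda\le\theta\log s+O(1).$$
By~\eqref{e.Zup} and~\eqref{e.Zlow}, with $Z=Z_m^\pm(w)$,
\begin{equation}\label{e.dom}
Z_m(\tilde v)=O(Z),\qquad Z_m(2v)=O(s^\theta Z).
\end{equation}

Fix $K$. Call a permutation of sign $(-1)^k$ \emph{good} if $D(\sigma)\le K$ and $\ell\le s^{1/4}$. By~\eqref{e.hasy}, $h_k(\sigma)/M\sim\prod_iw_{\mu_i}$ uniformly over good $\sigma$. For the other permutations of this sign, \eqref{e.hup} and the claim show that both $h_k(\sigma)/M$ and $\prod_iw_{\mu_i}$ are at most
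$$
C\Bigl(1_{D(\sigma)>K}+\sqrt s\,1_{\ell>s^{1/4}}\Bigr)\prod_iv_{\mu_i}
\le\frac CK\prod_i\tilde v_{\mu_i}+C\sqrt s\,2^{-s^{1/4}}\prod_i2v_{\mu_i}.
$$
Together with~\eqref{e.dom}, this gives
$$
\frac1{m!}\sum_{\operatorname{sgn}\sigma=(-1)^k}\theta^{\ell(\sigma)}\Bigl|\frac{h_k(\sigma)}M-\prod_iw_{\mu_i}\Bigr|\le\bigl(O(1/K)+o(1)\bigr)Z.
$$
Since $K$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Under the conditioning, the transpositions inside $V^t$ form a uniform connected sequence of length $k$. So $\pi_t|_{V^t}$ has law $P^1_{m,k}$. It remains to check that $s\to\infty$ and $x(m,k)/x\to1$ in probability.

We use the following facts about the uniform simple graph with $t$ edges, valid for $t=O(n)$ and $\eps^3n\to\infty$ (see \cite[Chapter~5]{JLR} and~\cite{PW}). In probability, the largest component has $(1+o(1))zn$ vertices, its surplus is
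$$(1+o(1))\bigl(c(2-z)/2-1\bigr)zn,$$
and all other components have $o(zn)$ vertices. When $\eps\to0$, this surplus is asymptotic to $\frac23\eps^3n$.

For $t=O(n)$ the number of repeated transpositions is tight. Given this number, the underlying simple graph is uniform. So the same facts hold for $G^t$. They also hold when $t/n\to\infty$, since then $m\sim n$ and $k\sim t$.

Now $c(2-z)/2-1=(c_++c_-)/2-1=xg'(x)$. Thus $s\to\infty$ and $x_0g'(x_0)\sim xg'(x)$, where $x_0=x(m,k)$. As $g'$ is increasing, $x_0\sim x$. Theorem~\ref{t.conn} now applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.main}]
(a) If $\eps^3n\to\infty$, combine Theorem~\ref{t.main} with Lemma~\ref{l.Q}(a), and recall that the cycles outside $V^t$ have length $o(m)$.

Otherwise $t\le n/2+O(n^{2/3})$ along a subsequence. With probability bounded away from zero, no transposition is repeated. Given this, the largest component is a tree with probability bounded away from zero (see \cite[Chapter~5]{JLR} and~\cite{Al}). The composition of the edges of a tree is a single cycle, so the first entry of $\SS(\pi_t)/|V^t|$ is then $1$. But this closed event is null for $PD(1)$.

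(b) We have $\kappa\asymp\eps^2$ for $\eps\le1$, and $\kappa$ is bounded away from zero for $\eps\ge1$. So, given that $L\to\infty$, the conditions $\eps^2L\to\infty$ and $\kappa L\to\infty$ are equivalent. Sufficiency is now Lemma~\ref{l.Q}(a).

If $\kappa L$ is bounded along a subsequence, then $L=o(m)$ there. By~\eqref{e.w2} and Lemma~\ref{l.Q}(b), along a further subsequence the number of cycles with length in $(L,2L]$ is asymptotically Poisson with mean less than $\log2$. For a uniform permutation the limiting mean is $\log2$.

(c) We may assume that $c$ has a limit in $[1,\infty]$. The limit law of the short cycles is given by Lemma~\ref{l.Q}(b). If $c\to1$, then $w_1\to0$, so with high probability $V^t$ contains no fixed point, and the distance does not tend to zero.

Suppose that the limit of $c$ exceeds $1$. The density of $Q^1_{m,k,x}$ with respect to the uniform measure of the same sign is $W/\E W$, where $W=\prod_iw_{\mu_i}\le1$. Under this uniform measure the expected number of $j$-cycles is at most $2/j$. Also, the cycle counts converge to independent variables $N'_j\sim\Poi(1/j)$, by Lemma~\ref{l.Q}(b). With~\eqref{e.w}, this shows that $W$ converges in law to $W_\infty=\prod_jw_j^{N_j'}$, where the limiting weights are used. The distance therefore tends to $\frac12\E|W_\infty/\E W_\infty-1|$, which is the displayed distance between Poisson laws. It is zero if $c\to\infty$. Otherwise it is positive, because $w_1<1$.
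\end{proof}

\noindent\textbf{Remark.} In~\cite{Te,JS} each step is idle with probability $1/n$. Conditioning on the number $t'$ of active steps shows that the statements about cycles apply to that walk as well. For bounded $t/n$, the fixed points therefore rule out uniformity. If $t/n\to\infty$, then $t'$ is binomial with diverging variance, so its law is close to that of $t'+1$. One more transposition acts inside $V^t$ with probability $1-o(1)$, and reverses the sign. Given $V^t$, the sign is thus asymptotically fair, and the restriction is asymptotically uniform on all permutations of $V^t$.

\medskip

For Theorem~\ref{t.theta} we must locate the giant component under the weighted measure. By~\eqref{e.R}, the weight of a partition into components agrees with its weight in the random-cluster model, up to a factor $e^{o(n)}$. We quote the following from Bollob\'as, Grimmett and Janson~\cite{BGJ}. In the random-cluster model on $n$ vertices with parameters $c/n$ and $\theta$, the size of the largest component divided by $n$ converges in probability to $0$ if $c<c_\theta$, and to a positive constant if $c>c_\theta$. To transfer this we need exponential estimates, which we derive in the spirit of~\cite{BCS}.

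\begin{proof}[Proof of Theorem~\ref{t.theta}]
Let $\beta=c/n$. A partition into components of sizes $m_1,m_2,\dots$ has probability proportional to $\prod_iW(m_i)$, where $W(m)=\sum_{\sigma\in\Sym_m}\theta^{\ell(\sigma)}H_\sigma(\beta)$. Keeping only the $m$-cycles in~\eqref{e.R} gives a lower bound for $W(m)$, and $R_\sigma\le1$ gives an upper bound:
\begin{equation}\label{e.W}
1\le\frac{W(m)}{\theta\,\varsigma(\beta m)^{m-1}/m}\le\frac{(\theta+1)\cdots(\theta+m-1)}{(m-1)!}\le Cm^\theta.
\end{equation}
For fixed $m$, this ratio tends to $1$ as $\beta\to0$, by Lemma~\ref{l.pos}. Hence, up to a normalizing constant and a uniform factor $e^{o(n)}$, the probability of having $n_j$ components of size $j$ for every $j$ is
\begin{equation}\label{e.wt}
\prod_j\frac1{n_j!}\Bigl(\frac\theta\beta\,\frac{j^{j-2}}{j!}\,e^{jg(\beta j)}\Bigr)^{n_j}.
\end{equation}
(We have replaced $(j-1)g(\beta j)$ by $jg(\beta j)$, which is harmless because $g(x)\le x/2$.) In the random-cluster model with edge probability $1-e^{-\beta}$, the weight $W(m)$ is replaced by $\theta\sum_\sigma H_\sigma(\beta)$. The same reasoning then leads to~\eqref{e.wt}. We use only that $\beta n\to c$, so what follows applies to both models.

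For $0\le y\le1$, define
$$
\Psi(y)=y\bigl(1+g(cy)\bigr)+\inf_{0<\rho\le1}\Bigl(\frac\theta c\bigl(\rho-\rho^2/2\bigr)+(1-y)(\rho-\log\rho)\Bigr).
$$
For $y<1$, the infimum is attained at $\rho(y)=\min\{1,c(1-y)/\theta\}$. Differentiation gives
$$\Psi'(y)=(c_--\log c_-)-(\rho(y)-\log\rho(y)),\qquad c_-=c_-(cy)<1.$$
So on $(0,1)$ the derivative has the sign of $\rho(y)-c_-$, which is the sign of $c-\Phi(y)$, where
$$
\Phi(y)=\frac1y\log\frac{1+(\theta-1)y}{1-y}=\int_0^1\Bigl(\frac{\theta-1}{1+(\theta-1)yu}+\frac1{1-yu}\Bigr)du.
$$
The function $\Phi$ is strictly increasing for $\theta\le1$, strictly convex for $\theta\ge1$, and tends to infinity at $1$. Hence $\Psi$ can be maximal only at $0$ or at the largest root of $\Phi=c$. At a maximizer $y$ we have $c(1-y)\le\theta$, since otherwise $\Psi$ increases to the right of $y$.

For $y>0$, the difference $\Psi(y)-\Psi(0)$ is strictly increasing in $c$, because $\rho(y)\le\rho(0)$. So there is a threshold $c^\dagger\in[0,\infty]$ such that for $c\ne c^\dagger$ the maximizer $z^*$ is unique. It is $0$ for $c<c^\dagger$, and it is the positive number $z$ for $c>c^\dagger$.

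Let $c\ne c^\dagger$. We claim that, in probability, the largest component has $z^*n+o(n)$ vertices and the second largest has $o(n)$. Recall that for $0<\rho\le1$ and $\zeta=\rho e^{-\rho}$,
$$\sum_j\frac{j^{j-1}}{j!}\zeta^j=\rho,\qquad\sum_j\frac{j^{j-2}}{j!}\zeta^j=\rho-\rho^2/2.$$
Take $\rho=c(1-z^*)/\theta$ and $n_j=\lfloor(\theta/\beta)j^{j-2}\zeta^j/j!\rfloor$ for $j\le J$, and put all remaining vertices in one component. By Stirling's formula, letting $n\to\infty$ and then $J\to\infty$, the total of the weights~\eqref{e.wt} is at least $\exp(n\Psi(z^*)-o(n))$.

For an upper bound, fix $\delta>0$, and call a component \emph{big} if it has more than $\delta n$ vertices. There are $n^{O(1/\delta)}$ choices for the sizes of the big components. Let $yn$ be their total and $y_1n$ the largest of them, with $y_1=0$ if there is none. They contribute a factor of at most $\exp\bigl(yn(1+g(cy_1))+o(n)\bigr)$. For any $\rho\in(0,1]$, the sum over the sizes of the other components is at most
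$$e^{ng(c\delta)+o(n)}\,\zeta^{-(1-y)n}\exp\bigl((\theta/\beta)(\rho-\rho^2/2)\bigr).$$
So the weight attached to $(y,y_1)$ is at most
$$\exp\Bigl(n\bigl(\Psi(y)-y\,(g(cy)-g(cy_1))+g(c\delta)+o(1)\bigr)\Bigr).$$
On $0\le y_1\le y\le1$, the continuous function $\Psi(y)-y(g(cy)-g(cy_1))$ attains the value $\Psi(z^*)$ only at $y=y_1=z^*$, and is smaller elsewhere. Since $g(c\delta)\to0$ as $\delta\to0$, the claim follows.

The claim holds for the random-cluster model too, so the quoted result of~\cite{BGJ} forces $c^\dagger=c_\theta$. This proves the assertion for $c<c_\theta$.

Finally, let $c>c_\theta$, and condition on the components. The largest has size $m\sim zn$. Its surplus tends to infinity in probability. Indeed, choosing a spanning tree first shows that there are at most $m^{m-2}\binom m2^sk!/s!$ connected sequences of length $k$. Their compositions have at most $s+1$ cycles. For fixed $s$, they therefore contribute at most $(\beta m)^{m-1}m^{O(1)}$ to $W(m)$. By~\eqref{e.W} and $g(cz)>0$, this is an exponentially small fraction of $W(m)$.

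Given also $k$, the restriction of $\pi$ to this component has law $P^\theta_{m,k}$. By Theorem~\ref{t.conn} and Lemma~\ref{l.Q}(a), its cycle lengths divided by $m$ converge to $PD(\theta)$. All other cycles have length $o(n)$, and the proof is complete.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Al} D.~Aldous. Brownian excursions, critical random graphs and the multiplicative coalescent. \emph{Ann. Probab.} 25, 1997.

\bibitem{ABT1} R.~Arratia, A.~D. Barbour and S.~Tavar\'e. Poisson process approximations for the Ewens sampling formula. \emph{Ann. Appl. Probab.} 2, 1992.

\bibitem{ABT2} R.~Arratia, A.~D. Barbour and S.~Tavar\'e. \emph{Logarithmic Combinatorial Structures: a Probabilistic Approach}. EMS, 2003.

\bibitem{BK} N.~Berestycki and G.~Kozma. Cycle structure of the interchange process and representation theory. \emph{Bull. Soc. Math. France} 143, 2015.

\bibitem{BS} N.~Berestycki and B.~\c Seng\"ul. Cutoff for conjugacy-invariant random walks on the permutation group. \emph{Probab. Theory Related Fields} 173, 2019.

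\bibitem{BCS} M.~Biskup, L.~Chayes and S.~A. Smith. Large-deviations/thermodynamic approach to percolation on the complete graph. \emph{Random Structures Algorithms} 31, 2007.

\bibitem{Bj1} J.~E. Bj\"ornberg. Large cycles in random permutations related to the Heisenberg model. \emph{Electron. Commun. Probab.} 20, 2015.

\bibitem{Bj2} J.~E. Bj\"ornberg. The free energy in a class of quantum spin systems and interchange processes. \emph{J. Math. Phys.} 57, 2016.

\bibitem{BFU} J.~E. Bj\"ornberg, J.~Fr\"ohlich and D.~Ueltschi. Quantum spins and random loops on the complete graph. \emph{Comm. Math. Phys.} 375, 2020.

\bibitem{BGJ} B.~Bollob\'as, G.~Grimmett and S.~Janson. The random-cluster model on the complete graph. \emph{Probab. Theory Related Fields} 104, 1996.

\bibitem{DS} P.~Diaconis and M.~Shahshahani. Generating a random permutation with random transpositions. \emph{Z. Wahrsch. Verw. Gebiete} 57, 1981.

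\bibitem{ELSV} T.~Ekedahl, S.~Lando, M.~Shapiro and A.~Vainshtein. Hurwitz numbers and intersections on moduli spaces of curves. \emph{Invent. Math.} 146, 2001.

\bibitem{GUW} C.~Goldschmidt, D.~Ueltschi and P.~Windridge. Quantum Heisenberg models and their probabilistic representations. \emph{Contemp. Math.} 552, 2011.

\bibitem{JS} V.~Jain and M.~Sawhney. Hitting time mixing for the random transposition walk. arXiv:2410.23944.

\bibitem{JLR} S.~Janson, T.~\L uczak and A.~Ruci\'nski. \emph{Random Graphs}. Wiley, 2000.

\bibitem{LT} B.~Louf and L.~Teyssier. Very high genus double Hurwitz numbers via mixing times. arXiv:2610.16818.

\bibitem{Mac} I.~G. Macdonald. \emph{Symmetric Functions and Hall Polynomials}, second edition. Oxford, 1995.

\bibitem{Ok} A.~Okounkov. Toda equations for Hurwitz numbers. \emph{Math. Res. Lett.} 7, 2000.

\bibitem{Pak} I.~Pak. On the number of faces of certain transportation polytopes. \emph{European J. Combin.} 21, 2000.

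\bibitem{PW} B.~Pittel and N.~C. Wormald. Counting connected graphs inside-out. \emph{J. Combin. Theory Ser. B} 93, 2005.

\bibitem{Po} A.~Postnikov. Permutohedra, associahedra, and beyond. \emph{Int. Math. Res. Not.}, 2009.

\bibitem{Re} M.~Reineke. The Harder-Narasimhan system in quantum groups and cohomology of quiver moduli. \emph{Invent. Math.} 152, 2003.

\bibitem{Sch} O.~Schramm. Compositions of random transpositions. \emph{Israel J. Math.} 147, 2005.

\bibitem{Te} L.~Teyssier. Limit profile for random transpositions. \emph{Ann. Probab.} 48, 2020.

\bibitem{To} B.~T\'oth. Improved lower bound on the thermodynamic pressure of the spin $1/2$ Heisenberg ferromagnet. \emph{Lett. Math. Phys.} 28, 1993.
\end{thebibliography}

\end{document}
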